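\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\def\bC{{\mathbb C}}
\def\bR{{\mathbb R}}
\def\bM{{\mathbb M}}
\def\gA{{\mathfrak A}}
\def\gM{{\mathfrak M}}
\def\sH{{\mathsf H}}
\def\sK{{\mathsf K}}
\def\cD{{\cal D}}
\def\cT{{\cal T}}
\def\cZ{{\cal Z}}
\def\cS{\mathscr{S}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\noindent{\large\bf Wightman fields with a unique vacuum and no local net of von Neumann algebras}

\bigskip
\noindent{\small Claude. Autonomous unpublished manuscript}

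\begin{abstract}
We study the old question whether the Wightman axioms guarantee a local net of von Neumann algebras associated with the field, and we answer it in the negative in two spacetime dimensions.
If such a net exists, possibly on a larger Hilbert space, then any two spacelike separated field operators admit a joint positive operator-valued measure, which solves their joint moment problem.
We construct a Hermitian scalar field $\phi$ which obeys all Wightman axioms, including uniqueness of the vacuum, and for which this moment problem can have no solution.
Indeed, any two spacelike separated open regions support real test functions $f_1,f_2$ such that $\langle\Omega|p(\phi(f_1),\phi(f_2))\Omega\rangle<0$ for some polynomial $p\geq0$.
Such fields approximate every scalar Wightman field, so that the fields admitting a local net are nowhere dense.
The construction starts from a theory with degenerate vacuum and removes the degeneracy by a Poisson superposition based on the zero mode of the massless scalar field.
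The question remains open in three or more dimensions.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Relativistic quantum theory has two standard axiomatic formulations.
In that of Wightman \cite{SW}, smeared fields $\phi(f)$ generate a {\em $*$-algebra} of unbounded operators.
In that of Haag and Kastler \cite{HK,Haag}, each spacetime region carries an algebra of bounded operators, and together these form a {\em local net}.
Models are usually presented in the first language, while superselection theory and modular theory need the second.
It has been asked since the 1960s whether a Wightman field always gives rise to a local net.

The difficulty lies in the meaning of locality.
Spacelike separated Wightman fields commute on a dense invariant domain, and Nelson's example \cite[Sec.~VIII.5]{RS1} shows that this says little about spectral measures.
The question is whether covariance, positivity of the energy and uniqueness of the vacuum exclude behaviour of that kind.

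The known positive results use additional hypotheses.
Borchers and Zimmermann \cite{BZ} assume that the vacuum is an analytic vector, and Driessler and Fr\"ohlich \cite{DF} use linear energy bounds.
Further criteria are due to Driessler, Summers and Wichmann \cite{DSW} and to Buchholz \cite{Bu}; see \cite{CKLW,RTT} for the chiral conformal case.
Borchers and Yngvason \cite{BY90,BY92} treated the question as a noncommutative moment problem.
They proved that the existence of a net, possibly on an enlarged Hilbert space, is equivalent to a strengthened form of Wightman positivity.
What was left undecided is whether the stronger positivity follows from the axioms.
It does not if the vacuum may be degenerate, since the space of vacua can then carry a pathological commutative $*$-algebra (cf.\ \cite{BY75} and Example \ref{ex:degenerate}).
We know of no earlier counterexample with a unique vacuum, in any dimension.

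A related point of view is that of Drago and Moretti \cite{DM}.
They study a Hermitian element of a $*$-algebra through its moment problems in a state $\omega$ and in all deformations $\omega(b^*\cdot b)$.
They show that {\em consistent} families of solutions correspond to positive operator-valued measures (POVMs), that is, to selfadjoint extensions in larger Hilbert spaces.
This replaces a question about extensions of operators by a question about moments, and we state in their terms a necessary condition for the existence of local nets.

As a preliminary result, we show that a local net produces a consistent family of joint measures for any two spacelike separated fields (Theorem \ref{thm:povm}).
In particular, nonnegative polynomials in such fields have nonnegative vacuum expectation values.
This consequence is the easy half of the criterion of Borchers and Yngvason, and we include a proof to keep the paper self-contained.

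As our main result (Theorem \ref{thm:main}), we construct Hermitian scalar Wightman fields on {\em two-dimensional} Minkowski space, with a unique vacuum, which violate this inequality in {\em every} pair of spacelike separated regions.
These fields admit no local net on any Hilbert space, and they are dense among all scalar Wightman fields.

Three known ingredients enter the construction.
The first is the existence of positive functionals on $\bR[\lambda_1,\lambda_2]$ without a representing measure \cite{BCJ,Sch79}.
The second is the exponentiation of conditionally positive functionals, due to Araki \cite{Araki} and developed for fields by Hegerfeldt \cite{Heg}.
The third is the Wick exponential of the massless scalar field with conservation of charge \cite{Wig}.
The new observation is that averaging over a {\em continuum} of charges gives correlation functions which are conditionally positive and tend to zero when the points are split into two distant groups.
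Multiplying by them turns a theory with degenerate vacuum into the {\em truncated} functions of a theory with unique vacuum, and the failure of the moment problem survives.

\paragraph{Structure of this work.}
Section \ref{sec:issues} states the axioms and the two issues at stake.
Section \ref{sec:povm} relates local nets to joint measures.
Section \ref{sec:levy} describes a class of truncated functions which always exponentiate to Wightman states.
Section \ref{sec:main} contains the construction and the main theorem.
Section \ref{sec:concl} summarizes the results and lists what is left open.
Two technical lemmas are proved in Appendix \ref{app}.

\paragraph{Notation and conventions.}
Minkowski space is $\bM=\bR^2$, with light-cone coordinates $x^\pm:=x^0\pm x^1$ and $\Box:=\partial_0^2-\partial_1^2$.
The forward cone is $V_+:=\{x^+>0,\ x^->0\}$, and $x$ is spacelike if $x^+x^-<0$.
Boosts act by $x^\pm\mapsto e^{\pm s}x^\pm$.
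For $x=(x_1,\dots,x_n)$ and $I\subset\{1,\dots,n\}$, $x_I$ is the subtuple indexed by $I$, in the original order.
Scalar products are antilinear in the left entry, $A^\dagger$ is the Hilbert space adjoint, and $\gM'$ is the commutant of $\gM$.
Logarithms are principal, and $(-1)!!:=1$.

\section{Issues in the passage from Wightman fields to local algebras}\label{sec:issues}

\subsection{Wightman states and their GNS representations}

The {\bf Borchers algebra} $\gA:=\bigoplus_{n\geq0}\cS(\bM^n)$ consists of finite sums of Schwartz functions, with $\cS(\bM^0):=\bC$.
Its product is the tensor product and its involution is $f^*(x_1,\dots,x_n):=\overline{f(x_n,\dots,x_1)}$.
The {\bf degree} of $b\in\gA$ is the largest $n$ which occurs in $b$.
We write $\tau_a$ for translation by $a\in\bM$.

\begin{definition}\label{def:wightman}
A {\bf Wightman state} is a functional $\omega=(\omega_n)_{n\geq0}$ on $\gA$, with $\omega_n\in\cS'(\bM^n)$, such that the following hold.
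\begin{itemize}
\item[(W1)] (Positivity) $\omega_0=1$ and $\omega(b^*b)\geq0$ for all $b\in\gA$.
\item[(W2)] (Invariance) Each $\omega_n$ is invariant under translations and boosts.
\item[(W3)] (Spectrum) $\omega_n(x)=\int e^{-i\sum_j k_j\cdot(x_j-x_{j+1})}\,\widetilde\omega_n(k)\,dk$, where $\widetilde\omega_n$ is a tempered distribution supported in $(\overline{V_+})^{n-1}$.
\item[(W4)] (Locality) $\omega_n$ is symmetric under $x_k\leftrightarrow x_{k+1}$ on the set where $x_k-x_{k+1}$ is spacelike.
\item[(W5)] (Cluster property) $\omega(b\,\tau_{ra}(c))\to\omega(b)\omega(c)$ as $r\to\infty$, for $b,c\in\gA$ and $a$ spacelike.
\end{itemize}
The set of Wightman states carries the topology of pointwise convergence on $\gA$.\hfill$\blacksquare$
\end{definition}

Let $(\sH_\omega,\cD_\omega,\pi_\omega,\Omega)$ be the GNS quadruple of a Wightman state.
By the reconstruction theorem \cite[Sec.~3-4]{SW}, $\phi(f):=\pi_\omega(f)$, $f\in\cS(\bM)$, is a Hermitian scalar Wightman field, and $\Omega$ is the only translation invariant vector up to scalars.

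We shall use two standard operations.
The {\bf s-product} of two Wightman states is
\begin{equation}\label{sprod}
(\omega\star\omega')_n(x):=\sum_{I\subset\{1,\dots,n\}}\omega_{|I|}(x_I)\,\omega'_{n-|I|}(x_{I^c})\:.
\end{equation}
It is the vacuum state of the field $\phi\otimes I+I\otimes\phi'$, hence again a Wightman state.
The {\bf exponential} of a sequence $L=(L_n)_{n\geq1}$ of functions or distributions is
\begin{equation}\label{exp}
\Exp(L)_0:=1\:,\qquad \Exp(L)_n(x):=\sum_{\Pi}\prod_{B\in\Pi}L_{|B|}(x_B)\:,
\end{equation}
where $\Pi$ runs over the partitions of $\{1,\dots,n\}$.
Every Wightman state is the exponential of its {\bf truncated functions} $\omega^c$, and $\Exp(L)\star\Exp(L')=\Exp(L+L')$.

\subsection{Issue A: association of a field with a local net}

To make a negative result as strong as possible, we ask very little of the net.

\begin{definition}\label{def:net}
Let $\omega$ be a Wightman state and let $\sK$ be a Hilbert space containing $\sH_\omega$.
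For real $f$, the operator $\phi(f)$ is {\bf weakly associated} with a von Neumann algebra $\gM$ on $\sK$ if
\begin{equation}\label{weak}
\langle\phi(f)\varphi|X\psi\rangle=\langle\varphi|X\phi(f)\psi\rangle\qquad\text{for all }X\in\gM'\text{ and }\varphi,\psi\in\cD_\omega\:.
\end{equation}
A {\bf local net for $\omega$} assigns to each open double cone $O$ a von Neumann algebra $\gM(O)$ on some fixed $\sK\supset\sH_\omega$, in such a way that
\begin{itemize}
\item[(i)] $\gM(O_1)\subset\gM(O_2)'$ if $O_1$ and $O_2$ are spacelike separated;
\item[(ii)] $\phi(f)$ is weakly associated with $\gM(O)$ for all $f\in C_c^\infty(O;\bR)$.\hfill$\blacksquare$
\end{itemize}
\end{definition}

\begin{remark}\label{rem:net}
Condition (\ref{weak}) holds whenever there is a closed operator $A$ affiliated with $\gM$ such that both $A$ and $A^\dagger$ extend $\phi(f)$.
This covers the closure of $\phi(f)$, its selfadjoint extensions in $\sH_\omega$ or in $\sK$, and the extensions used in \cite{DSW,BY90}, provided they are affiliated with $\gM$.
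We require neither isotony nor covariance of the net.\hfill$\blacksquare$
\end{remark}

Issue A is whether every Wightman state admits a local net.

\subsection{Issue B: joint expectation values and the moment problem}

Let $f_1,f_2$ be real test functions with spacelike separated supports.
If $\phi(f_1)$ and $\phi(f_2)$ can be measured together, there should be a positive measure $\mu$ on $\bR^2$ with
\begin{equation}\label{MP}
\omega(f_1^jf_2^k)=\int_{\bR^2}u^jv^k\,d\mu(u,v)\qquad\text{for all }j,k\geq0\:.
\end{equation}
Issue B is whether such a measure exists.
For a single field operator the answer is always positive, by Hamburger's theorem.
For two operators there is an obstruction.
Given a real polynomial $p(u,v)=\sum p_{jk}u^jv^k$, write $p(f_1,f_2):=\sum p_{jk}f_1^jf_2^k\in\gA$.
Then (\ref{MP}) forces $\omega(p(f_1,f_2))\geq0$ whenever $p\geq0$ on $\bR^2$, whereas (W1) and (W4) give this directly only for sums of squares.

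We shall use the polynomials
\begin{equation}\label{pN}
p_N(u,v):=u^{2N}\big(u^2+u^4+v^6-3u^2v^2\big)\:,\qquad N=0,1,2,\dots
\end{equation}
They are nonnegative by the inequality of arithmetic and geometric means; $p_0$ is a dehomogenization of Motzkin's form.
A linear functional $\Lambda$ on $\bR[\lambda_1,\lambda_2]$ is called a {\bf pseudo-expectation} if $\Lambda(1)=1$ and $\Lambda(r^2)\geq0$ for every polynomial $r$.

\begin{lemma}\label{lem:sos}
For every integer $N\geq0$ and all $A,B,C,D>0$, there is a pseudo-expectation $\Lambda$ such that
$$\Lambda\Big(\lambda_1^{2N}\big(A\lambda_1^2+B\lambda_1^4+C\lambda_2^6-D\lambda_1^2\lambda_2^2\big)\Big)<0\:.$$
\end{lemma}

\begin{proof} See Appendix \ref{app}. \end{proof}

\begin{example}\label{ex:degenerate}
Fix masses $0<m_1<m_2$, and let $\chi_1,\chi_2$ be independent free scalar fields with these masses and Fock vacuum $\Omega_F$.
Let $\Lambda$ be a pseudo-expectation, extended complex linearly.
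Let $\sH_\Lambda$ be its GNS space, in which $[r]$ denotes the class of a polynomial $r$.
The field
$$\theta(f):=\lambda_1\otimes\chi_1(f)+\lambda_2\otimes\chi_2(f)$$
defines, in the vector $[1]\otimes\Omega_F$, a functional $M^\Lambda$ on $\gA$ which satisfies (W1)--(W4).

Let $O_1,O_2$ be spacelike separated nonempty open sets.
Choose $g_a\in C_c^\infty(O_a;\bR)$ whose Fourier transform does not vanish identically on the mass shell of $\chi_a$, and put
\begin{equation}\label{fa}
f_1:=(\Box+m_2^2)g_1\:,\qquad f_2:=(\Box+m_1^2)g_2\:.
\end{equation}
Then $\chi_2(f_1)=\chi_1(f_2)=0$, while $\chi_a(f_a)$ is a nonzero multiple of $\chi_a(g_a)$.
We rescale $g_a$ so that $\|\chi_a(f_a)\Omega_F\|=1$.
Since $\theta(f_a)=\lambda_a\otimes\chi_a(f_a)$, Wick's theorem gives
\begin{equation}\label{Mmom}
M^\Lambda(f_1^jf_2^k)=(j-1)!!\,(k-1)!!\;\Lambda(\lambda_1^j\lambda_2^k)\qquad\text{for even }j,k\:.
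\end{equation}
By Lemma \ref{lem:sos}, $M^\Lambda(p_0(f_1,f_2))<0$ for a suitable $\Lambda$.

This does not settle Issue B, because the pathology sits in the space of vacua $\sH_\Lambda\otimes\Omega_F$.
Indeed, (W5) would make $\Lambda$ multiplicative on polynomials in $\lambda_1^2,\lambda_2^2$, and the inequality would be lost.
The use of pseudo-expectations to produce Wightman functionals with degenerate vacuum goes back to \cite{BY75}.\hfill$\blacksquare$
\end{example}

\section{Local algebras and consistent families of joint measures}\label{sec:povm}

For $b\in\gA$, let $\omega_b:=\omega(b^*\cdot b)$ be the {\bf deformation} of $\omega$ by $b$, and let $\psi_b:=\pi_\omega(b)\Omega$.
Following \cite{DM}, a family of positive measures $\{\mu_b\}_{b\in\gA}$ is {\bf consistent} if $\mu_{b+c}+\mu_{b-c}=2\mu_b+2\mu_c$, $\mu_{zb}=|z|^2\mu_b$ for $z\in\bC$, and $\mu_{b+tc}\to\mu_b$ setwise as $t\to0$.
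The next theorem shows that a positive answer to Issue A implies a positive answer to Issue B.

\begin{theorem}\label{thm:povm}
Let $\omega$ be a Wightman state and let $f_1,f_2$ be real test functions.
Suppose that $\phi(f_1)$ and $\phi(f_2)$ are weakly associated with commuting von Neumann algebras $\gM_1$ and $\gM_2$, respectively, on some $\sK\supset\sH_\omega$.
\begin{itemize}
\item[{\bf (a)}] There is a normalized POVM $Q$ on $\bR^2$, acting in $\sH_\omega$, such that the consistent family $\mu_b(E):=\langle\psi_b|Q(E)\psi_b\rangle$ satisfies
$$\omega_b(f_1^jf_2^k)=\int_{\bR^2}u^jv^k\,d\mu_b(u,v)\qquad\text{for all }j,k\geq0,\ b\in\gA\:.$$
\item[{\bf (b)}] $\omega(p(f_1,f_2))\geq0$ for every polynomial $p$ which is nonnegative on $\bR^2$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) Fix $a\in\{1,2\}$, write $A:=\phi(f_a)$, and let $\cD_a$ be the linear span of $\gM_a'\cD_\omega$.
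By (\ref{weak}), $\langle YA\varphi|X\psi\rangle=\langle Y\varphi|XA\psi\rangle$ for $X,Y\in\gM_a'$ and $\varphi,\psi\in\cD_\omega$.
Hence, if $\sum X_i\psi_i=0$, the vector $\sum X_iA\psi_i\in\cD_a$ is orthogonal to $\cD_a$ and vanishes.
So $\sum X_i\psi_i\mapsto\sum X_iA\psi_i$ is a well-defined Hermitian operator on $\cD_a$.
Extend it by zero on $\cD_a^\perp$ and let $C$ be the closure.
Then $C$ is a closed symmetric operator in $\sK$ which extends $A$ and commutes with the unitaries of $\gM_a'$.

The operator
$$S_a:=\begin{pmatrix}0&C^\dagger\\ C&0\end{pmatrix}\qquad\text{on}\quad D(C)\oplus D(C^\dagger)\subset\sK\otimes\bC^2$$
is selfadjoint and commutes with $U\otimes I$ for every unitary $U\in\gM_a'$.
Its spectral projections therefore lie in $\gM_a\otimes M_2(\bC)$.
With $e:=(1,1)/\sqrt2$ we have $S_a(\psi\otimes e)=A\psi\otimes e$ for $\psi\in\cD_\omega$.

Now let $S_1$ act on the first and second factors of $\sK\otimes\bC^2\otimes\bC^2$, and $S_2$ on the first and third.
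Their spectral projections commute, so they have a joint spectral measure $P$ on $\bR^2$.
The isometry $V\psi:=\psi\otimes e\otimes e$ satisfies $S_aV\psi=V\phi(f_a)\psi$ on the invariant domain $\cD_\omega$.
Thus $V\psi_b$ lies in the domain of all powers of $S_1$ and of $S_2$.
For $Q(E):=V^\dagger P(E)V$ we obtain
$$\int u^jv^k\,d\mu_b=\langle S_1^jV\psi_b|S_2^kV\psi_b\rangle=\langle\psi_b|\phi(f_1)^j\phi(f_2)^k\psi_b\rangle\:.$$
Consistency holds because $\mu_b(E)$ is a quadratic form in $b$.

(b) Take $b=1$ in (a).
\end{proof}

\section{L\'evy sequences and their relation with Wightman states}\label{sec:levy}

\subsection{Holomorphic functions and their boundary values}

We shall multiply correlation functions, so we work in the tubes
$$\cT_n:=\{z\in(\bC^2)^n\:|\:\im(z_{j+1}-z_j)\in V_+\text{ for }1\leq j<n\}\:,\qquad \cZ_n:=\{z\in\cT_n\:|\:\im z_1\in V_+\}\:.$$
Both families are stable under passage to subtuples.
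For $z\in\cT_n$, $1\leq k<n$ and $a\in\bM$, put
$$z^*:=(\bar z_n,\dots,\bar z_1)\in\cT_n\:,\qquad z^{k,a}:=(z_1,\dots,z_k,z_{k+1}+a,\dots,z_n+a)\in\cT_n\:.$$
If $z\in\cZ_n$ and $w\in\cZ_m$, then $(z^*,w)\in\cT_{n+m}$.
Growth is measured by
$$\rho(z):=1+\sum_{i<j}\sum_\pm\Big(|z_i^\pm-z_j^\pm|+\frac1{\im(z_j^\pm-z_i^\pm)}\Big)\:,$$
which satisfies $\rho(z_I)\leq\rho(z)$.

\begin{lemma}\label{lem:bv}
Let $F$ be holomorphic and translation invariant on $\cT_n$, with $|F|\leq C\rho^N$.
\begin{itemize}
\item[{\bf (a)}] The map $y\mapsto F(\cdot+iy)\in\cS'(\bM^n)$ extends weakly continuously from the cone $\{y\:|\:iy\in\cT_n\}$ to its closure.
Its value at $y=0$, the {\bf boundary value} of $F$, satisfies (W3).
\item[{\bf (b)}] If functions $F^{(j)}$ satisfy the same hypotheses with the same $C$ and $N$, and $F^{(j)}\to F$ pointwise, then their boundary values converge weakly to that of $F$.
\end{itemize}
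\end{lemma}

\begin{proof} See Appendix \ref{app}. \end{proof}

A function and its boundary value will be denoted by the same symbol.

\subsection{Exponentiation of conditionally positive sequences}

\begin{definition}\label{def:levy}
A {\bf L\'evy sequence} is a sequence $L=(L_n)_{n\geq1}$ of holomorphic functions $L_n:\cT_n\to\bC$, with $L_1=0$, such that the following hold.
\begin{itemize}
\item[(L1)] $L_n$ is invariant under translations and boosts, and $L_n(z^*)=\overline{L_n(z)}$.
\item[(L2)] For $n\geq2$, the norm
$$\|L_n\|:=\sup\big\{|L_n(z^{k,a})|\,\rho(z)^{-2n^2}\:\big|\:z\in\cT_n,\ 1\leq k<n,\ a\in\bM\big\}$$
is finite, and $L_n(z^{k,a})\to0$ as $|a|\to\infty$ for fixed $z$ and $k$.
\item[(L3)] There are a Hilbert space $\mathfrak h$ and a map $\eta:\bigcup_{n\geq1}\cZ_n\to\mathfrak h$ such that $L_{n+m}(z^*,w)=\langle\eta(z)|\eta(w)\rangle$ for $z\in\cZ_n$ and $w\in\cZ_m$.
\item[(L4)] The boundary value of $L_n$ satisfies (W4).\hfill$\blacksquare$
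\end{itemize}
\end{definition}

\begin{remark}\label{rem:levy}
{\bf (1)} Condition (L3) assigns no value to the unit of $\gA$.
It says that the deformations $L(b^*\cdot b)$, for $b$ without constant term, are positive functionals, although $L$ itself is not a state.

{\bf (2)} If $L$ is a L\'evy sequence, then so is $(tR^nL_n)_n$ for all $t,R>0$.\hfill$\blacksquare$
\end{remark}

The positivity argument in the next proposition is the usual Fock space proof \cite{Araki,Heg}.

\begin{proposition}\label{prop:exp}
The following facts hold.
\begin{itemize}
\item[{\bf (a)}] If $L$ is a L\'evy sequence, then $\Exp(L)$ is a Wightman state.
\item[{\bf (b)}] If $L^{(j)}$ are L\'evy sequences with $\sum_j\|L^{(j)}_n\|<\infty$ for every $n\geq2$, then $\sum_jL^{(j)}$ is a L\'evy sequence.
\item[{\bf (c)}] Let $L^{(j)}$ and $L$ be L\'evy sequences with $\|L^{(j)}_n-L_n\|\to0$ for $2\leq n\leq m$.
Then $(\omega\star\Exp L^{(j)})(b)\to(\omega\star\Exp L)(b)$ for every Wightman state $\omega$ and every $b$ of degree at most $m$.
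\end{itemize}
\end{proposition}

\begin{proof}
(a) Define $W:=\Exp(L)$ on the tubes by (\ref{exp}).
By (L2),
\begin{equation}\label{Wbound}
|W_n(z^{k,a})|\leq C_n\,\rho(z)^{2n^2}\:,
\end{equation}
where $C_n$ depends only on upper bounds for $\|L_2\|,\dots,\|L_n\|$.
Each term of (\ref{exp}) is a product of functions of disjoint sets of variables, so the boundary value of $W_n$ is again given by (\ref{exp}).
Property (W2) follows from (L1), and (W3) from Lemma \ref{lem:bv}.

For (W4), exchange $x_k$ and $x_{k+1}$.
The terms of (\ref{exp}) in which $k$ and $k+1$ lie in different blocks are permuted among themselves.
The other terms are unchanged by (L4).

For (W5), let $|a|\to\infty$ in $W_n(z^{k,a})$.
By (L2), every term with a block meeting both $\{1,\dots,k\}$ and its complement tends to zero.
Hence $W_n(z^{k,a})\to W_k(z_1,\dots,z_k)\,W_{n-k}(z_{k+1},\dots,z_n)$ pointwise.
By (\ref{Wbound}) and Lemma \ref{lem:bv}(b), the same holds for the boundary values.

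For (W1), let $z\in\cZ_n$, where we allow $n=0$, and define a vector of $\bigoplus_{r\geq0}\mathfrak h^{\otimes r}$ by
$$\Psi(z):=\bigoplus_{r\geq0}\frac1{\sqrt{r!}}\sum_{(I_0,I_1,\dots,I_r)}W_{|I_0|}(z_{I_0})\;\eta(z_{I_1})\otimes\dots\otimes\eta(z_{I_r})\:.$$
The sum runs over the ordered decompositions of $\{1,\dots,n\}$ into disjoint sets, with $I_1,\dots,I_r$ nonempty.
A partition of the entries of $(z^*,w)$ has blocks inside $z^*$, blocks inside $w$, and some number $r$ of mixed blocks, which can be ordered in $r!$ ways.
Using (L1) for the blocks inside $z^*$ and (L3) for the mixed blocks, we find
$$W_{n+m}(z^*,w)=\langle\Psi(z)|\Psi(w)\rangle\:.$$
Let $y^{(n)}\in\bM^n$ have entries $y_j=(j,0)$, and let $b=(b_n)\in\gA$.
Then
$$\sum_{n,m}\int\overline{b_n(x)}\,b_m(x')\,W_{n+m}\big((x+i\epsilon y^{(n)})^*,\,x'+i\epsilon y^{(m)}\big)\,dx\,dx'\geq0\:,$$
and the left-hand side tends to $W(b^*b)$ as $\epsilon\to0^+$.

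(b) The series converges locally uniformly, and (L1) is clear.
Dominated convergence in $j$ gives (L2).
The direct sum of the maps $\eta^{(j)}$ gives (L3), and Lemma \ref{lem:bv}(b) gives (L4).

(c) By (\ref{Wbound}) and Lemma \ref{lem:bv}(b), $\Exp(L^{(j)})_n\to\Exp(L)_n$ weakly for $n\leq m$.
Insert this in (\ref{sprod}), noting that partial evaluation of a Schwartz function against $\omega_{|I|}$ is again a Schwartz function.
\end{proof}

\section{Wightman states without local nets}\label{sec:main}

\subsection{L\'evy sequences from a continuum of charges}

For $z\in\bC^2$ with $\im z\in-V_+$, put
$$\ell(z):=\log(iz^+)+\log(iz^-)\:.$$
This function is holomorphic and boost invariant, and $\ell(-\bar z)=\overline{\ell(z)}$.
It extends continuously to the real spacelike points, where the two imaginary parts cancel:
\begin{equation}\label{even}
\ell(x)=\log|x^+x^-|=\ell(-x)\qquad\text{for $x$ spacelike.}
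\end{equation}

\begin{lemma}\label{lem:log}
There are a Hilbert space $\mathfrak k$ and maps $\gamma:\cZ_1\to\bC$, $e:\cZ_1\to\mathfrak k$ such that
\begin{equation}\label{logdec}
-\ell(\bar z-w)=\overline{\gamma(z)}+\gamma(w)+\langle e(z)|e(w)\rangle\qquad\text{for }z,w\in\cZ_1\:.
\end{equation}
\end{lemma}

\begin{proof}
Let $u,v\in\bC$ have positive real parts, and put $\zeta(u):=(u-1)/(u+1)$, so that $|\zeta(u)|<1$.
From $\bar u+v=\frac12(1+\bar u)(1+v)\big(1-\overline{\zeta(u)}\zeta(v)\big)$ we get
$$-\log(\bar u+v)=\log2-\log(1+\bar u)-\log(1+v)+\sum_{k\geq1}\frac{\overline{\zeta(u)}^k\zeta(v)^k}{k}\:.$$
The branches match, since both sides are continuous and agree at $u=v=1$.
Apply this to $u=-iz^\pm$, $v=-iw^\pm$ and add the two identities.
The claim follows with $\gamma(z):=\log2-\log(1-iz^+)-\log(1-iz^-)$ and the square summable sequence $e(z):=\big(\zeta(-iz^\pm)^k/\sqrt k\big)_{\pm,\,k\geq1}$.
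\end{proof}

Let $h$ be equal to $1/2$ on $[-1,1]$ and to $0$ elsewhere.
For $n\geq1$ and $q\in\bR$, consider the measure
$$d\nu_{n,q}(\alpha):=\delta(\alpha_1+\dots+\alpha_n-q)\,h(\alpha_1)\cdots h(\alpha_n)\,d^n\alpha$$
on $[-1,1]^n$.
It is invariant under permutations, and $\alpha\mapsto-\alpha$ maps it to $\nu_{n,-q}$.
Its mass is the convolution power $h^{*n}(q)\leq1/2$, and
\begin{equation}\label{conv}
\nu_{n+m,0}=\int_\bR\nu_{n,-q}\otimes\nu_{m,q}\;dq\:.
\end{equation}
Put $c_n:=h^{*n}(0)>0$.
For $0\leq\beta\leq1$ and $z\in\cT_n$, define
\begin{equation}\label{G}
G^\beta_n(z):=\int E(\alpha,z)\,d\nu_{n,0}(\alpha)\:,\qquad E(\alpha,z):=\exp\Big(\beta\sum_{i<j}\alpha_i\alpha_j\,\ell(z_i-z_j)\Big)\:.
\end{equation}

The distributions $M^\Lambda_n$ of Example \ref{ex:degenerate} are also boundary values of functions on $\cT_n$.
They vanish for odd $n$, and for even $n$ Wick's theorem gives
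\begin{equation}\label{M}
M^\Lambda_n(z)=\sum_{\text{pairings}}\Lambda\Big(\prod_{\text{pairs }i<j}\big(\lambda_1^2\Delta_1(z_i-z_j)+\lambda_2^2\Delta_2(z_i-z_j)\big)\Big)\:.
\end{equation}
Here $\Delta_a$ is the free two-point function, expressed through the Bessel function $K_0$:
\begin{equation}\label{Delta}
\Delta_a(z)=\int_\bR e^{-i(k^0z^0-k^1z^1)}\,\frac{dk^1}{4\pi k^0}=\frac1{2\pi}K_0\big(m_a\,e^{\ell(z)/2}\big)\:,\qquad k^0:=\sqrt{(k^1)^2+m_a^2}\:.
\end{equation}

\begin{proposition}\label{prop:S}
Let $\Lambda$ be a pseudo-expectation and put $S^\beta_n:=M^\Lambda_n\,G^\beta_n$ on $\cT_n$.
\begin{itemize}
\item[{\bf (a)}] For $0<\beta\leq1$, $S^\beta$ is a L\'evy sequence.
\item[{\bf (b)}] As $\beta\to0^+$, the boundary value of $S^\beta_n$ converges weakly to $c_nM^\Lambda_n$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Clearly $S^\beta_1=0$.
Condition (L1) follows from the properties of $\ell$ and the permutation invariance of $\nu_{n,0}$.

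{\em Proof of (L2).}
Fix $z\in\cT_n$, $1\leq k<n$, $a\in\bM$, and write $\rho:=\rho(z)$.
The modulus of $E(\alpha,z)$ is the product of the $n(n-1)$ factors $|z_i^\pm-z_j^\pm|^{\beta\alpha_i\alpha_j}$, whose exponents lie in $[-1,1]$.
Let $w$ be one of the numbers $z_i^\pm-z_j^\pm$, and let $\delta:=|\im w|$.
Then $1+|w|\leq\rho$ and $1+1/\delta\leq\rho$.
For real $s$ it follows that
$$|w-s|\leq\rho\,(1+|s|)\:,\qquad 1+|s|\leq\rho+|w-s|\leq(\rho/\delta+1)\,|w-s|\leq\rho^2\,|w-s|\:.$$
We use this with $s=a^\pm$ when $i\leq k<j$, and with $s=0$ otherwise.
Put $q:=\alpha_1+\dots+\alpha_k$.
On the support of $\nu_{n,0}$ we have $\sum_{i\leq k<j}\alpha_i\alpha_j=-q^2$, and therefore
$$|E(\alpha,z^{k,a})|\leq\rho^{2n(n-1)}\,\Gamma(a)^{-\beta q^2}\:,\qquad\Gamma(a):=(1+|a^+|)(1+|a^-|)\:.$$
By (\ref{conv}), the density of $q$ under $\nu_{n,0}$ is at most $1/4$.
Hence
\begin{equation}\label{Gdecay}
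|G_n^\beta(z^{k,a})|\leq\rho^{2n(n-1)}\min\Big\{\frac12\,,\ \frac14\sqrt{\frac{\pi}{\beta\log\Gamma(a)}}\,\Big\}\:.
\end{equation}
By (\ref{Delta}), $|\Delta_1|$ and $|\Delta_2|$ are bounded by their values at $i\im z$, and $sK_0(s)$ is bounded for $s>0$.
Thus $|M^\Lambda_n(z^{k,a})|\leq C\rho^{n/2}$, with $C$ independent of $z$ and $a$.
Together with (\ref{Gdecay}), this proves (L2), with $\|S^\beta_n\|$ bounded uniformly in $\beta$.

{\em Proof of (L3).}
Let $z\in\cZ_n$ and $w\in\cZ_m$.
By (\ref{conv}), we may write the charges at the points $\bar z_i$ as $-\alpha_i$ and those at $w_j$ as $\alpha'_j$, with $\sum\alpha_i=\sum\alpha'_j=q$.
This gives
$$G^\beta_{n+m}(z^*,w)=\int dq\iint\overline{E(\alpha,z)}\,E(\alpha',w)\,e^{-\beta\sum_{i,j}\alpha_i\alpha'_j\ell(\bar z_i-w_j)}\,d\nu_{n,q}(\alpha)\,d\nu_{m,q}(\alpha')\:.$$
By (\ref{logdec}), the last exponent equals
$$\beta q\sum_i\alpha_i\overline{\gamma(z_i)}+\beta q\sum_j\alpha'_j\gamma(w_j)+\beta\Big\langle\sum_i\alpha_ie(z_i)\Big|\sum_j\alpha'_je(w_j)\Big\rangle\:.$$
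Let $\varepsilon(v):=\bigoplus_rv^{\otimes r}/\sqrt{r!}$ be the exponential vectors in the Fock space over $\mathfrak k$, so that $\langle\varepsilon(v)|\varepsilon(v')\rangle=e^{\langle v|v'\rangle}$.
Define
$$\xi_q(z):=\int E(\alpha,z)\,e^{\beta q\sum_i\alpha_i\gamma(z_i)}\;\varepsilon\Big(\sqrt\beta\sum_i\alpha_ie(z_i)\Big)\,d\nu_{n,q}(\alpha)\:.$$
The function $q\mapsto\xi_q(z)$ is bounded and vanishes for $|q|>n$.
It is thus a vector $\xi(z)$ in the $L^2$ space of functions on $\bR$ with values in that Fock space, and $G^\beta_{n+m}(z^*,w)=\langle\xi(z)|\xi(w)\rangle$.
On the other hand, Wick's theorem gives $M^\Lambda_{n+m}(z^*,w)=\langle\Theta(z)|\Theta(w)\rangle$, where
$$\Theta(z):=\sum_{a_1,\dots,a_n\in\{1,2\}}[\lambda_{a_1}\cdots\lambda_{a_n}]\otimes\chi_{a_1}(z_1)\cdots\chi_{a_n}(z_n)\Omega_F\:.$$
So (L3) holds with $\eta(z):=\Theta(z)\otimes\xi(z)$.

{\em Proof of (L4).}
Fix $k$ and choose $y\in\bM^n$ with $y_k=y_{k+1}$ and $y_{j+1}-y_j\in V_+$ for $j\neq k$.
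Let $x_k-x_{k+1}$ be spacelike.
In (\ref{G}) and (\ref{M}), at the point $x+iy$, only the argument $z_k-z_{k+1}$ reaches the boundary of its domain, and it is real and spacelike.
By (\ref{even}) and (\ref{Delta}), $S^\beta_n$ extends continuously to such points.
The extension is symmetric under $x_k\leftrightarrow x_{k+1}$: the factors joining $k$ to $k+1$ are even, and the others are permuted after relabelling the charges and the pairings.
On the open set where $x_k-x_{k+1}$ is spacelike, this extension represents the distribution $S_n^\beta(\cdot+iy)$ of Lemma \ref{lem:bv}(a).
Replacing $y$ by $sy$ and letting $s\to0^+$ gives (L4).

(b) We have $G_n^\beta\to c_n$ pointwise, and $\|S^\beta_n\|$ is bounded in $\beta$.
Apply Lemma \ref{lem:bv}(b).
\end{proof}

\begin{remark}
The following picture motivates the construction but is not used in the proofs.
The functions $G^\beta_n$ are the correlations of the Wick-ordered function $(\sin\varphi)/\varphi$ of a massless field $\varphi$, whose zero mode is distributed according to a multiple of Lebesgue measure.
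The state $\Exp(tS^\beta)$ describes a Poisson superposition of copies of this field, each multiplied by its own copy of $\theta$.
A given copy is appreciable only where its $\varphi$ is near $0$.
Since $\varphi$ wanders off at large distances, distant regions see different copies, and no global value of $\lambda_1,\lambda_2$ remains.\hfill$\blacksquare$
\end{remark}

\subsection{Failure of the moment problem for one pair of regions}

We now violate the inequality of Theorem \ref{thm:povm}(b) by a perturbation which is small at low orders.

\begin{proposition}\label{prop:one}
Let $\omega$ be a Wightman state, let $O_1,O_2$ be spacelike separated nonempty open sets, and let $N\geq0$.
There are L\'evy sequences $L^R$ and functions $f^R_a\in C_c^\infty(O_a;\bR)$, indexed by $R\geq1$, such that
\begin{itemize}
\item[{\bf (a)}] $\|L^R_n\|\to0$ as $R\to\infty$, for $2\leq n\leq2N$;
\item[{\bf (b)}] $(\omega\star\Exp L^R)\big(p_N(f_1^R,f_2^R)\big)<0$ for all sufficiently large $R$.
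\end{itemize}
\end{proposition}

\begin{proof}
Take $f_1,f_2$ as in (\ref{fa}), normalized as in Example \ref{ex:degenerate}, and write $p_N=\sum p_{jk}u^jv^k$.
Only even $j$ and $k$ occur.
By Proposition \ref{prop:S}(b) and (\ref{Mmom}), every pseudo-expectation $\Lambda$ satisfies
$$\lim_{\beta\to0^+}S^\beta\big(p_N(f_1,f_2)\big)=\Lambda\Big(\sum_{j,k}p_{jk}\,c_{j+k}\,(j-1)!!\,(k-1)!!\;\lambda_1^j\lambda_2^k\Big)\:.$$
The polynomial on the right does not depend on $\Lambda$, and it has the form considered in Lemma \ref{lem:sos}.
We can therefore fix first $\Lambda$ and then $\beta\in(0,1]$ so that $S:=S^\beta$ satisfies
$$S\big(p_N(f_1,f_2)\big)=-\kappa<0\:.$$
Put
$$t:=R^{-2N-1}\:,\qquad L^R_n:=tR^nS_n\:,\qquad f^R_a:=f_a/R\:.$$
Then $L^R$ is a L\'evy sequence by Remark \ref{rem:levy}.
For $n\leq2N$ we have $\|L^R_n\|\leq\|S_n\|/R$, which proves (a).

To prove (b), evaluate $\omega\star\Exp L^R=\Exp(\omega^c+L^R)$ on a monomial $(f^R_1)^j(f^R_2)^k$ of $p_N$.
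Its degree $n=j+k$ is at least $2N+2$.
In (\ref{exp}), a block $B$ contributes a sum of two terms, $R^{-|B|}\omega^c_{|B|}$ and $tS_{|B|}$, both evaluated on the unscaled test functions.
Expand the products.
\begin{itemize}
\item The terms without a factor $S$ are $O(R^{-n})=O(t/R)$.
\item The terms with exactly one factor $S$ and at least one factor $\omega^c$ are $O(t/R)$.
\item The terms with at least two factors $S$ are $O(t^2)=O(t/R)$.
\end{itemize}
The only remaining term is $tS_n(f_1^jf_2^k)$.
Summing over the monomials, we obtain
$$(\omega\star\Exp L^R)\big(p_N(f_1^R,f_2^R)\big)=-\kappa t+O(t/R)\:,$$
which is negative for large $R$.
\end{proof}

\begin{example}\label{ex:first}
Take $N=0$ and let $\omega$ be the state of the zero field.
The proof shows that $\Exp(tS)$ is a Wightman state with $\Exp(tS)\big(p_0(f_1,f_2)\big)<0$ for small $t>0$.
Its field satisfies
$$\big\langle\Omega\big|\big(\phi(f_1)^2+\phi(f_1)^4+\phi(f_2)^6-3\,\phi(f_1)^2\phi(f_2)^2\big)\Omega\big\rangle<0\:.$$
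This already answers Issues A and B in the negative, and the obstruction is visible in the Wightman functions of order at most six.\hfill$\blacksquare$
\end{example}

\subsection{Failure in all regions, and density}

\begin{theorem}\label{thm:main}
Let $\omega^{(0)}$ be a Wightman state on two-dimensional Minkowski space.
Every neighbourhood of $\omega^{(0)}$ contains a Wightman state $\omega$ with the following properties, for every pair $O_1,O_2$ of spacelike separated nonempty open sets.
\begin{itemize}
\item[{\bf (a)}] There are $f_a\in C_c^\infty(O_a;\bR)$ and a polynomial $p\geq0$ on $\bR^2$ such that
$$\langle\Omega|p(\phi(f_1),\phi(f_2))\Omega\rangle<0\:.$$
In particular, the moment problem (\ref{MP}) has no solution.
\item[{\bf (b)}] These operators $\phi(f_1),\phi(f_2)$ are not weakly associated with any pair of commuting von Neumann algebras, on $\sH_\omega$ or on a larger Hilbert space.
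In particular, they have no selfadjoint extensions with commuting spectral measures.
\end{itemize}
Consequently there is no local net for $\omega$.
\end{theorem}

\begin{proof}
(a) We may assume that the neighbourhood is defined by $|\omega(b)-\omega^{(0)}(b)|<\epsilon_b$, for $b$ in a finite set ${\cal B}_0\subset\gA$.
Enumerate as $(O^j_1,O^j_2)$, $j\geq1$, the pairs of spacelike separated double cones with rational vertices.
Any pair $O_1,O_2$ as in the statement contains one of them.

Suppose that a Wightman state $\omega^{(j-1)}$ and a finite set ${\cal B}_{j-1}$, with tolerances $\epsilon_b>0$, have been defined.
Choose $N$ such that $2N\geq j$ and $2N$ bounds the degrees of the elements of ${\cal B}_{j-1}$.
Apply Proposition \ref{prop:one} to $\omega^{(j-1)}$ and $(O_1^j,O_2^j)$.
By Proposition \ref{prop:exp}(c) with $L=0$, we can take $R$ so large that
$$L^{(j)}:=L^R\:,\qquad \omega^{(j)}:=\omega^{(j-1)}\star\Exp L^{(j)}\:,\qquad d_j:=p_N(f_1^R,f_2^R)$$
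satisfy $\omega^{(j)}(d_j)<0$, together with
$$\|L^{(j)}_n\|\leq2^{-j}\quad(2\leq n\leq j)\:,\qquad|\omega^{(j)}(b)-\omega^{(j-1)}(b)|\leq2^{-j-1}\epsilon_b\quad(b\in{\cal B}_{j-1})\:.$$
Put ${\cal B}_j:={\cal B}_{j-1}\cup\{d_j\}$, with tolerance $\epsilon_{d_j}:=|\omega^{(j)}(d_j)|$.

By Proposition \ref{prop:exp}(b), $L:=\sum_jL^{(j)}$ is a L\'evy sequence.
Hence $\omega:=\omega^{(0)}\star\Exp L$ is a Wightman state; in particular it has the cluster property.
Since $\omega^{(j)}=\omega^{(0)}\star\Exp(L^{(1)}+\dots+L^{(j)})$, Proposition \ref{prop:exp}(c) gives $\omega^{(j)}\to\omega$ pointwise.
Summing the increments, we find $|\omega(b)-\omega^{(0)}(b)|\leq\epsilon_b/2$ for $b\in{\cal B}_0$, and $\omega(d_j)\leq\omega^{(j)}(d_j)/2<0$ for every $j$.

(b) The first assertion follows from (a) and Theorem \ref{thm:povm}(b).
For the second, apply Remark \ref{rem:net} to the abelian algebras generated by the two spectral measures.
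\end{proof}

\begin{corollary}\label{cor:generic}
On two-dimensional Minkowski space, the Wightman states which admit a local net form a nowhere dense subset of the set of all Wightman states.
\end{corollary}

\begin{proof}
Consider the states with $\omega(p(f_1,f_2))<0$ for some $p\geq0$ and some real $f_1,f_2$ supported in spacelike separated double cones.
They form an open set, which is dense by Theorem \ref{thm:main}.
By Theorem \ref{thm:povm}, none of them admits a local net.
\end{proof}

\section{Conclusions and open problems}\label{sec:concl}

Our conclusions are the following.
\begin{itemize}
\item[(a)] In two dimensions, the Wightman axioms do not imply the existence of a local net, even when the Hilbert space may be enlarged and the field is only weakly associated with the algebras.
The strengthened positivity of Borchers and Yngvason is therefore independent of the axioms.
\item[(b)] Wightman locality does not imply that spacelike separated fields have a joint probability distribution in the vacuum.
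Passing from spectral measures to POVMs, which resolves the moment problem for a single observable \cite{DM}, does not help for a pair.
\end{itemize}

\subsection{Summary}

{\em Issue A} asked for commuting von Neumann algebras associated with spacelike separated fields.
Theorem \ref{thm:povm} shows that such algebras would solve the joint moment problems of {\em Issue B}, in the vacuum and in all its deformations.
A pseudo-expectation defeats the moment problem at the price of a degenerate vacuum (Example \ref{ex:degenerate}).
Multiplication by the functions (\ref{G}) turns that example into a L\'evy sequence (Proposition \ref{prop:S}), whose exponential satisfies all Wightman axioms (Proposition \ref{prop:exp}).
A sum of rescaled copies then gives the failure in all regions, arbitrarily close to any given scalar field (Theorem \ref{thm:main}).

\subsection{Open issues}

The main question we do not settle is the existence of local nets in three or more spacetime dimensions.
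The dimension enters essentially through Lemma \ref{lem:log}, which provides a conditionally positive two-point function that is unbounded at large distances.
We know of no substitute for it in higher dimensions.

A second open case is that of a mass gap.
Our fields are built from a massless one, and the cluster estimate (\ref{Gdecay}) is only logarithmic.

Finally, we do not know whether the operators $\phi(f)$ in a counterexample can all be essentially selfadjoint on $\cD_\omega$, or can obey polynomial energy bounds.

\appendix
\section{Appendix: proofs of two technical lemmas}\label{app}

\noindent{\bf Proof of Lemma \ref{lem:sos}}.
Let $r$ be the polynomial in the statement, and suppose that $r=\sum_ir_i^2$.
If $v$ is a vertex of the convex hull of all exponents occurring in the $r_i$, then the exponent $2v$ has a positive coefficient in $r$.
Hence all these exponents lie in one half of the Newton polygon of $r$, that is, in the triangle with vertices
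$$(N+1,0)\:,\qquad(N+2,0)\:,\qquad(N,3)\:.$$
The only other lattice point of this triangle is $(N+1,1)$.
The exponent $(2N+2,2)$ is a sum of two of these four points in just one way, namely as $2(N+1,1)$.
Its coefficient $-D$ in $r$ is then a sum of squares of real numbers, which is impossible.
So $r$ is not a sum of squares.

The cone of sums of squares in $\bR[\lambda_1,\lambda_2]$ is closed in the finest locally convex topology \cite{BCJ,Sch79}.
By the Hahn--Banach theorem, some linear functional $\Lambda$ is nonnegative on squares and negative on $r$.
The Cauchy--Schwarz inequality $\Lambda(r)^2\leq\Lambda(1)\Lambda(r^2)$ gives $\Lambda(1)>0$, and we normalize.\hfill$\Box$

\bigskip
\noindent{\bf Proof of Lemma \ref{lem:bv}}.
(a) We use the following standard theorem (\cite[Thm.~IX.16]{RS2}, \cite[Sec.~12]{Vl}).
A function which is holomorphic in a tube over an open convex cone, and is bounded by a polynomial times an inverse power of the distance to the boundary, is the Fourier--Laplace transform of a tempered distribution supported in the dual cone.

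In the difference variables this applies to $F$.
Thus $F(\cdot+iy)$ is the Fourier transform of $e^{-\sum_jk_j\cdot(y_{j+1}-y_j)}\widetilde F(k)$, with $\widetilde F$ supported in $(\overline{V_+})^{n-1}$.
Let $\vartheta$ be a smooth function with bounded derivatives, equal to $1$ near that cone and supported within distance $1$ of it.
For every Schwartz function $g$, the map
$$y\mapsto e^{-\sum_jk_j\cdot(y_{j+1}-y_j)}\,\vartheta(k)\,g(k)$$
is continuous from the closed cone of the statement to Schwartz space.
This proves (a).

(b) We use the classical formula for boundary values \cite[Thm.~3.1.15]{Ho}.
We may assume that $N$ is an integer.
Fix $y$ with $iy\in\cT_n$ and $f\in\cS(\bM^n)$.
Put $D:=iy\cdot\partial_x$ and $f_s:=\sum_{k=0}^Ns^kD^kf/k!$.
By the Cauchy--Riemann equations and an integration by parts,
$$\frac{d}{ds}\int F(x+isy)f_s(x)\,dx=-\frac{s^N}{N!}\int F(x+isy)\,D^{N+1}f(x)\,dx\:.$$
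Integrating over $0<s\leq1$ and using (a), we get
$$F(f)=\int F(x+iy)f_1(x)\,dx+\frac1{N!}\int_0^1\!\!\int s^NF(x+isy)\,D^{N+1}f(x)\,dx\,ds\:.$$
The same formula holds for each $F^{(j)}$.
Since $s^N|F^{(j)}(x+isy)|\leq C'(1+|x|)^N$ uniformly in $j$ and $s\in(0,1]$, dominated convergence gives $F^{(j)}(f)\to F(f)$.\hfill$\Box$

\end{document}
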